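\documentclass[10pt,leqno]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{compact}[thm]{Compactification Theorem}
\newtheorem{prepa}[thm]{Preparation Theorem}
\newtheorem{main}{Main Theorem}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\def\R{\mathbb R}
\def\C{\mathbb C}
\def\Z{\mathbb Z}
\def\NN{\mathcal N}
\def\e{\varepsilon}
\def\id{\mathrm{id}}
\def\im{\operatorname{Im}}
\def\g{\mathfrak g}
\def\n{\mathfrak n}

\title[Analytic diffeomorphisms of open manifolds]{Simplicity of groups of real analytic diffeomorphisms of open manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $M$ be a connected real analytic manifold diffeomorphic to the interior of a compact manifold with non-empty boundary. We prove that the group of analytic diffeomorphisms of $M$ isotopic to the identity is simple, although its smooth counterpart never is. When $M$ is a product with a line, for instance $\R^n$, every element is a product of a bounded number of conjugates of any non-trivial element and its inverse.
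\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

The normal subgroups of smooth diffeomorphism groups have been understood since the work of D.~Epstein \cite{Ep} and W.~Thurston \cite{Th}. For a connected manifold $M$, write $D(M)$ for the group of $C^\infty$ diffeomorphisms isotopic to the identity, and $D_c(M)$ for the subgroup given by compactly supported isotopies. Then $D_c(M)$ is simple.

Call $M$ \emph{of finite type} if it is diffeomorphic to the interior of a compact manifold, whose boundary may be empty. For open manifolds of finite type, the normal subgroups of $D(M)$ were described by W.~Ling and D.~McDuff, see \cite{Li,McD,Sch}. This group is never simple, since the elements equal to the identity near a given end form a proper normal subgroup.

All these results rest on diffeomorphisms with small support, and a connected real analytic manifold has no such analytic diffeomorphisms other than the identity. Put
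$$G(M):=D(M)\cap \mathrm{Diff}^\omega(M).$$
M.~Herman \cite{He} proved, using small divisors, that $G(M)$ is simple when $M$ is a torus, and raised the question for other closed manifolds. T.~Tsuboi \cite{Ts} proved that it is perfect for closed manifolds with suitable circle actions, and in dimensions $2$ and $3$.

We treat here the open case, for which we know of no earlier determination of the normal subgroups, even for $\R^n$. An analytic diffeomorphism is determined by its germ at any end, so the subgroups of Ling and McDuff leave no trace in $G(M)$. We show that no others appear.

\begin{main}
Let $M$ be a connected non-compact real analytic manifold of finite type. Then $G(M)$ is a simple group.
\end{main}

In particular $G(M)$ is perfect. Each of its elements is a finite product of time-one maps of complete analytic vector fields, because these maps generate a non-trivial normal subgroup. For products the result is uniform.

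\begin{main}
Let $M=M'\times\R$, where $M'$ is a connected real analytic manifold of finite type, possibly closed or a point. There is an integer $C$ such that, for all $f,g\in G(M)$ with $g\neq\id$, the diffeomorphism $f$ is a product of at most $C$ conjugates of $g^{\pm1}$ in $G(M)$.
\end{main}

Thus $G(\R^n)$ is uniformly perfect, and all its quasimorphisms and conjugation-invariant norms are bounded. For boundedness in the smooth category see \cite{BIP,Ry}. We prove nothing about manifolds of infinite type.

The difficulty specific to open manifolds is that nothing controls a diffeomorphism at infinity, neither its size nor the width of the complex domain to which it extends. We overcome it in two steps.

\medskip
$\bullet$ {\bf Compactification.} The group $G(M)$ is generated by \emph{dilatations}, which push the ends towards infinity. Each analytic dilatation has its own compactification, obtained by gluing a linear model to the ends. By uniqueness of analytic structures, this compactification is isomorphic to the standard one. So every analytic dilatation is conjugate to a diffeomorphism which extends to the double of $M$ (Theorem \ref{comp}).

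\medskip
$\bullet$ {\bf Preparation.} On the double, we factor a diffeomorphism close to the identity into pieces whose \emph{complex singularities} are localized. Conjugating each piece by a local expansion moves its singularities away from the real manifold. Modulo a normal subgroup, the domain of holomorphy is thereby doubled (Theorem \ref{prep}), and the problem becomes a Fredholm problem. This step could be read on any closed manifold, but we shall only use it on the double.

\medskip
The logical scheme is:
$$
\text{Compactification}+\text{Preparation}\ \Longrightarrow\ \text{Main Theorem 1},
$$
$$
\text{smooth part of Section \ref{s2}}\ \Longrightarrow\ \text{Main Theorem 2}.
$$

\medskip
\centerline{\bf Plan of the article}
\medskip

{\bf Section \ref{s1}.} We recall the approximation theorems and construct the double.

{\bf Section \ref{s2}.} We compactify dilatations, and show that they generate $G(M)$ and meet every non-trivial normal subgroup.

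{\bf Section \ref{s3}.} We prove Main Theorem 1 in dimension at least $2$, assuming the Preparation Theorem.

{\bf Section \ref{s4}.} We prove the Preparation Theorem.

{\bf Section \ref{s5}.} We prove Main Theorem 2, which contains Main Theorem 1 in dimension $1$. This section is independent of Sections \ref{s3} and \ref{s4}.

\section{Preliminaries on analytic manifolds}\label{s1}

Analytic means real analytic and smooth means $C^\infty$. Isotopies are smooth, with parameter $\lambda\in[0,1]$. We write $[a,b]=aba^{-1}b^{-1}$.

\subsection{Approximation}\label{approx}

Spaces of maps carry the strong (Whitney) $C^1$ topology. Diffeomorphisms form an open set, and $D(M)$ is a topological group.

By the theorem of Morrey and Grauert \cite{Mo,Gr}, an analytic manifold has a proper analytic embedding in some $\R^\ell$. Together with Whitney's approximation theorem, this shows that analytic maps between analytic manifolds are dense among smooth maps \cite[Chapter 2]{Hi}. Let $\pi$ be the analytic nearest-point retraction onto the embedded target. If $f_1$ is close to a diffeomorphism $f_0$, then
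\begin{equation}\label{seg}
f_\lambda=\pi\circ\big((1-\lambda)f_0+\lambda f_1\big)
\end{equation}
is an isotopy which stays close to $f_0$. Hence \emph{every smooth diffeomorphism between analytic manifolds can be approximated by analytic diffeomorphisms isotopic to it}. In particular $G(M)$ is dense in $D(M)$.

\begin{lem}\label{transfer}
Let $\mathcal U\subset D(M)$ be open, and let $f,g\in G(M)$.
\begin{enumerate}
\item If some element of $\mathcal U$ is a product of $k$ conjugates of $g^{\pm1}$ in $D(M)$, then some element of $\mathcal U$ is a product of $k$ conjugates of $g^{\pm1}$ in $G(M)$.
\item If $f$ is a product of $k\geq1$ elements of $\mathcal U\cup\mathcal U^{-1}$, these elements can be chosen analytic.
\end{enumerate}
\end{lem}

\begin{proof}
For (1), approximate the conjugating elements. For (2), approximate the first $k-1$ factors. The last factor is then determined, analytic, and close to the original one.
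\end{proof}

\subsection{The double}\label{double}

From now on $M$ is as in Main Theorem 1, of dimension $n$.

Give the smooth double of a compactification of $M$ an analytic structure, and approximate a smooth equation of the boundary by an analytic function $r$. Then $\{r\geq0\}$ is a compact analytic manifold whose interior is diffeomorphic to $M$. By \S\ref{approx} it is analytically diffeomorphic to $M$, and we identify the two. The flow of $\nabla r/|\nabla r|^2$, for an analytic metric, gives an analytic collar of the boundary $N$. Gluing two copies along this collar, we obtain:
\begin{itemize}
\item a closed analytic manifold $W=M\sqcup N\sqcup\iota(M)$, where $\iota$ is an analytic involution with fixed set $N$;
\item after rescaling $r$, an analytic collar $N\times(-4,4)\subset W$ on which $\iota(x,r)=(x,-r)$ and $M=\{r>0\}$.
\end{itemize}
Fix a smooth function $s$ on $M$, equal to $-\log r$ where $-\log r\geq-1$ and less than $-1$ elsewhere. Its sublevel sets are compact. A \emph{slab} is a set $\{s\in I\}$, with $I\subset[-1,\infty)$ a bounded interval. A \emph{reparametrization} is an element of $D(M)$ of the form $(x,s)\mapsto(x,\kappa(s))$, where $\kappa$ is a diffeomorphism of $[-1,\infty)$ equal to the identity near $-1$.

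Let $G(W,\iota)$ be the group of analytic diffeomorphisms of $W$ that are isotopic to the identity through smooth diffeomorphisms commuting with $\iota$. Its elements preserve $M$ and each component of $N$. By restriction we regard it as a subgroup of $G(M)$.

If $i$ is an analytic embedding of $W$, then $(i,i\circ\iota)$ embeds $W$ in some $\R^\ell$ so that $\iota$ is the restriction of an orthogonal involution. The retraction $\pi$ commutes with $\iota$. By averaging and retracting, the approximations of \S\ref{approx} can be made equivariant, and \eqref{seg} is equivariant when $f_0$ and $f_1$ are. Likewise, the $1$-jets of a smooth $\iota$-invariant vector field at finitely many points are those of an analytic $\iota$-invariant field: interpolate by a polynomial map, project by $D\pi$ and average.

\section{Dilatations}\label{s2}

\subsection{Compactification of a dilatation}

If $n\geq2$, choose an analytic vector field $V$ on $N$ whose time-one map $\varphi$ is not the identity on any component. If $n=1$, take $V=0$. Multiply $V-r\partial_r$ by a smooth even function of $r$, equal to $1$ for $|r|\leq1$ and to $0$ for $|r|\geq2$. Call the resulting field $Y$ and its time-one map $\sigma$. Then $\sigma$ commutes with $\iota$, is analytic on $\{|r|<1\}$, and
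$$\sigma(x,s)=(\varphi(x),s+1)\qquad\text{on }\{s\geq0\}.$$

\begin{defi}
A \emph{standard dilatation} is the endpoint $f_1$ of an isotopy of $M$ such that $f_0=\sigma$ and
$$s\circ f_\lambda>s+\tfrac12\quad\text{on }\{s\geq0\},\quad\text{for all }\lambda.$$
A \emph{dilatation} is a conjugate in $D(M)$ of a standard dilatation.
\end{defi}

By \eqref{seg}, both sets are open in $D(M)$.

\begin{compact}\label{comp}\
\begin{enumerate}
\item Every dilatation is conjugate in $D(M)$ to $\sigma k$ for some $k\in D_c(M)$.
\item Every analytic dilatation is conjugate in $G(M)$ to an element of $G(W,\iota)$ whose restriction to $N$ is conjugate to $\varphi$.
\end{enumerate}
\end{compact}

\begin{proof}
We may assume that the dilatation $f=f_1$ is standard. In case (2) this is achieved by approximating the conjugating map.

\emph{The space of orbits.} Put $F(\lambda,x)=(\lambda,f_\lambda(x))$ and $P=[0,1]\times\{s>0\}$. Then $F(\overline P)\subset P$ and $\bigcap_jF^j(\overline P)=\emptyset$. Let $\mathcal E=\bigcup_{j\geq0}F^{-j}(P)$, and denote its fibres over $[0,1]$ by $\mathcal E_\lambda$.

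Every compact subset of $\mathcal E$ lies in some $F^{-j}(P)\setminus F^j(\overline P)$. So $F$ generates a free and proper action of $\Z$ on $\mathcal E$. Every orbit meets $\overline P\setminus F(P)$, which is compact because $P$ has compact complement. Hence $\mathcal E/F\to[0,1]$ is a proper submersion, and it is trivial by Ehresmann's theorem. Lifting a trivialization, we get a smooth family of diffeomorphisms
$$q_\lambda:\mathcal E_0\to\mathcal E_\lambda,\qquad q_0=\id,\qquad q_\lambda\circ\sigma=f_\lambda\circ q_\lambda .$$

Suppose that $f$ is analytic. Then $\mathcal E_1/f$ is an analytic manifold. So is $\mathcal E_0/\sigma$, which is the mapping torus of $\varphi$. The diffeomorphism between them induced by $q_1$ is isotopic to an analytic one. After composing the trivialization with an isotopy of $\mathcal E_0/\sigma$, we may therefore assume in case (2) that $q_1$ is analytic on $\{s>0\}$.

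\emph{Extension to $M$.} Forward iterates of compact subsets of $\mathcal E$ tend to infinity. By equivariance, $q_\lambda$ and $q_\lambda^{-1}$ send sequences tending to infinity in $M$ to such sequences, uniformly in $\lambda$. Thus $q_\lambda(\{s\geq\frac12\})$ is closed, and the complement of $q_\lambda(\{s>1\})$ stays in a fixed compact set.

Let $\chi$ be a smooth function with support in $\{s>\frac12\}$ and equal to $1$ on $\{s\geq1\}$. Extend the time-dependent field $(\chi\,\partial_\lambda q_\lambda)\circ q_\lambda^{-1}$ by zero to $M$. The curves $\lambda\mapsto q_\lambda(x)$ with $s(x)\geq1$ are trajectories, and all other trajectories stay in a compact set. So the field generates an isotopy $h_\lambda$ of $M$, with $h_0=\id$ and $h_\lambda=q_\lambda$ on $\{s\geq1\}$. The isotopy
$$\sigma_\lambda=h_\lambda^{-1}f_\lambda h_\lambda$$
starts at $\sigma$ and is constantly equal to $\sigma$ on $\{s\geq1\}$. This proves (1).

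\emph{Gluing.} Let $f$ be analytic, and let $\mathcal A$ be the analytic structure of $W$. Consider three analytic structures: $h_1^*\mathcal A$ on $M$, its image under $\iota$ on $\iota(M)$, and $\mathcal A$ on $\{|r|<e^{-1}\}$. They agree on the overlaps, since $h_1$ is analytic on $\{s>1\}$. They define an analytic structure $\mathcal A'$ on the smooth manifold $W$, for which $\iota$ is analytic.

The maps $\sigma_\lambda$ extend to an equivariant isotopy of $W$, equal to $\sigma$ near $N$. The map $\sigma_1$ is analytic for $\mathcal A'$. By \S\ref{double} there is an equivariant analytic diffeomorphism $j:(W,\mathcal A)\to(W,\mathcal A')$, equivariantly isotopic to the identity. Then $H=h_1\circ j$ belongs to $G(M)$, and
$$H^{-1}fH=j^{-1}\sigma_1j\in G(W,\iota).$$
The restriction of this element to $N$ is $j^{-1}\varphi j$.
\end{proof}

\subsection{Generation by dilatations}

The two smooth lemmas below use the methods of Ling and McDuff \cite{Li,McD}. We include the proofs because we need their uniformity.

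\begin{lem}\label{four}
Every $f\in D(M)$ is a product of four dilatations or inverses of dilatations.
\end{lem}

\begin{proof}
Let $f_\lambda$ be an isotopy from $\id$ to $f$. The map $(\lambda,x)\mapsto f_\lambda(x)$ is proper. So we can choose levels $c_j\to\infty$ such that the tracks of the slabs $\{|s-c_j|\leq1\}$ lie in open slabs $S_j$ which tend to infinity and have pairwise disjoint closures.

By isotopy extension there is an isotopy $a_\lambda$ from $\id$, supported in $\bigcup S_j$, which agrees with $f_\lambda$ on each $\{|s-c_j|\leq1\}$. Put $b_\lambda=a_\lambda^{-1}f_\lambda$. Each of the isotopies $a_\lambda$ and $b_\lambda$ is the identity on a sequence of slabs, with non-empty interiors, tending to infinity.

After conjugation by a reparametrization, $a_\lambda$ is the identity on all the slabs $\{j\leq s\leq j+\frac34\}$ with $j\geq0$. It then preserves $\{s\geq0\}$ and changes $s$ there by at most $\frac14$. So $\sigma a_1$ is a standard dilatation, and $a_1=\sigma^{-1}(\sigma a_1)$. The same applies to $b_1$, and $f=a_1b_1$.
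\end{proof}

\begin{lem}\label{normal}
For each $k\in D_c(M)$ there is an integer $C(k)$ with the following property. If $g\in D(M)$ is not the identity on any neighbourhood of any end, then $\sigma k$ is a product of at most $C(k)$ conjugates of $g^{\pm1}$ in $D(M)$.
\end{lem}

\begin{proof}
By a ball we mean the interior of a smoothly embedded closed ball. Put $\tau(x,s)=(x,s+1)$ on $\{s\geq0\}$. Call a diffeomorphism \emph{elementary} if it is of one of two kinds:
\begin{enumerate}
\item[(a)] an element $a\in D_c(B)$, for a ball $B$;
\item[(b)] a product $\prod_{j\geq0}\tau^ja\tau^{-j}$, where $a\in D_c(B)$ and $\overline B\subset\{c<s<c+\frac12\}$ with $c\geq0$.
\end{enumerate}

We first show that $\sigma k$ is a finite product of elementary diffeomorphisms. For $k$ this is the usual fragmentation lemma \cite[Chapter 2]{Ba}. For $\sigma$, lift a fine partition of unity from $N\times\R/\Z$ and complete it on a compact set. This gives a finite partition of unity $\theta_1,\dots,\theta_m$ on $M$. Each $\theta_i$ is either supported in a ball, or equal to $\sum_{j\geq0}\theta\circ\tau^{-j}$ with $\theta$ supported in a ball as in (b).

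Let $F_i$ be the time-one map of $(\theta_1+\dots+\theta_i)Y/p$, so that $F_0=\id$ and $\sigma=F_m^p$. For a large integer $p$, the map $F_{i-1}^{-1}F_i$ and its natural isotopy are supported in the balls attached to $\theta_i$. They commute with $\tau$ near infinity. So $F_{i-1}^{-1}F_i$ is a product of finitely many elements of kind (a) and at most one of kind (b).

By Thurston's theorem \cite{Th,Ba}, the group $D_c(B)$ is perfect. Hence $\sigma k$ is a finite product of commutators $[a,b]$, where $a$ and $b$ are elementary, of the same kind and with the same ball $B$. This decomposition does not involve $g$. It remains to write each $[a,b]$ as a product of four conjugates of $g^{\pm1}$.

In case (b), choose points $p_j$ moved by $g$ in the end which contains $B$. Take $s(p_j)$ positive and increasing to infinity, so fast that the pairs $\{p_j,g(p_j)\}$ are disjoint. Choose balls $B_j\ni p_j$ so small that $U=\bigcup B_j$ is disjoint from $g(U)$. A reparametrization sends $\{c+j<s<c+j+\frac12\}$ onto a slab containing $p_j$. A further isotopy supported in these slabs sends the image of $\tau^j(B)$ into $B_j$. After conjugation in $D(M)$, the maps $a$ and $b$ are thus supported in $U$. In case (a) the same holds with a single small ball $U$.

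Now $ga^{-1}g^{-1}$ commutes with $a$ and $b$. Therefore $[a,b]=[[a,g],b]$, which is a product of four conjugates of $g^{\pm1}$.
\end{proof}

\begin{prop}\label{gen}
The analytic dilatations generate $G(M)$, and every non-trivial normal subgroup of $G(M)$ contains one of them.
\end{prop}

\begin{proof}
Let $\mathcal U$ be the open set of dilatations. The first assertion follows from Lemmas \ref{four} and \ref{transfer}(2). An analytic $g\neq\id$ is not the identity on any open set, so the second follows from Lemma \ref{normal} with $k=\id$ and Lemma \ref{transfer}(1).
\end{proof}

\section{Normal subgroups on the double}\label{s3}

In Sections \ref{s3} and \ref{s4} we assume $n\geq2$. We fix a normal subgroup $\NN$ of $G(W,\iota)$ \emph{without fixed point}: every point of $W$ is moved by some element of $\NN$. Our aim is to prove that $\NN=G(W,\iota)$.

\subsection{Complex tubes}

Let $W\subset\R^\ell$ be as in \S\ref{double}, and let $X\subset\C^\ell$ be a small complexification, with $X\cap\R^\ell=W$. The map $\pi$ extends to a holomorphic retraction onto $X$, which commutes with $\iota$ and with complex conjugation. For $z\in X$ put $x(z)=\pi(\operatorname{Re}z)\in W$. Then
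\begin{equation}\label{first}
z=x(z)+iv+O(|v|^2)\qquad\text{with } v\in T_{x(z)}W.
\end{equation}
The function $|\im z|^2$ is strictly plurisubharmonic. For $\e\leq\e_0$, with $\e_0$ small, the tubes
$$T_\e=\{z\in X:|\im z|<\e\}$$
are Stein and relatively compact in $X$. They form a basis of neighbourhoods of $W$.

We only consider open sets $\Omega$ with $W\subset\Omega\subset T_{\e_0}$ which are invariant under $\iota$ and conjugation. Let $E(\Omega)$ be the complex Banach space of bounded holomorphic $\iota$-invariant vector fields on $\Omega$, with the sup norm. Let $E_\R(\Omega)$ be the real subspace of fields which are real along $W$. For small $u\in E(\Omega)$ put
$$\langle u\rangle(z)=\pi(z+u(z)).$$
Every equivariant holomorphic map $\Omega\to X$ uniformly close to the inclusion is $\langle u\rangle$ for a unique small $u$. If $u$ is real and small, then $\langle u\rangle$ restricts to an element of $G(W,\iota)$.

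Suppose that $\Omega'\subset\Omega$ is at distance at least $\delta\in(0,1]$ from $X\setminus\Omega$. Cauchy's inequalities and the contraction principle give constants $c,C$, depending only on $X$ and $\e_0$, with the following property. If $u\in E(\Omega)$ and $v\in E(\Omega')$ have norms less than $c\delta$, then on $\Omega'$
\begin{equation}\label{compose}
\begin{aligned}
\langle u\rangle\circ\langle v\rangle&=\langle w\rangle,&\quad \|w-u-v\|&\leq C\delta^{-1}(\|u\|+\|v\|)^2,\\
\langle u\rangle^{-1}&=\langle w'\rangle,&\quad \|w'+u\|&\leq C\delta^{-1}\|u\|^2 .
\end{aligned}
\end{equation}
The maps $(u,v)\mapsto w$ and $u\mapsto w'$ are bounded and pointwise holomorphic on complex lines. So they are holomorphic maps between Banach spaces. Note that the \emph{inner} map of a composition loses none of its domain.

The following statement is proved in Section \ref{s4}.

\begin{prepa}\label{prep}
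For every small enough $\e>0$ there is a holomorphic map $R$, from a neighbourhood of $0$ in $E(T_\e)$ to $E(T_{2\e})$, with $R(0)=0$ and the following property. If $u$ is real, then $R(u)$ is real and
$$\langle u\rangle\equiv\langle R(u)\rangle\pmod\NN .$$
\end{prepa}

\subsection{Velocities of curves in $\NN$}

Consider germs of real analytic curves $\gamma:(\R,0)\to(E_\R(T_{\e'}),0)$, for some $\e'>\e$, such that $\langle\gamma(t)\rangle\in\NN$ for all small $t$. Let $\n_\e\subset E_\R(T_\e)$ be the set of restrictions of their velocities $\gamma'(0)$. By \eqref{compose} it is a vector space.

\begin{prop}\label{dense}
For every small enough $\e$, the closure $\overline{\n_\e}$ contains the restriction of every element of $E_\R(T_{2\e})$.
\end{prop}

\begin{proof}
Let $p\in W$, and choose $\nu\in\NN$ with $q=\nu^{-1}(p)\neq p$. Since $\nu$ preserves $M$ and $N$, we also have $q\neq\iota(p)$. There is an analytic invariant field $\xi$ with $\xi(p)\neq0$ and $\xi(q)=0$. For $p\in N$ this uses $n\geq2$. The curve $[\exp t\xi,\nu]$ lies in $\NN$, and its velocity $w=\xi-\nu_*\xi$ does not vanish at $p$. As $w$ is invariant, there is an invariant analytic function $c$ whose derivative $w(c)$ does not vanish at $p$.

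By compactness, finitely many such pairs $(w_j,c_j)$ satisfy
$$S:=\sum_jw_j(c_j)^4>0\quad\text{on }W.$$
Fix $\e_1<\e_0$ such that the corresponding curves and functions extend holomorphically to a neighbourhood of $\overline{T_{\e_1}}$, on which $S$ has no zero. Let $A$ be the ring of holomorphic functions on $T_{\e_1}$ which are invariant and real along $W$. Let $\g$ be the Lie algebra of holomorphic vector fields with the same properties. Put
$$I=\{w\in\g:\ w|_{T_\e}\in\overline{\n_\e}\ \text{ for all }\e<\e_1\}.$$
This is a vector space which contains the $w_j$.

\emph{$I$ is an ideal of $\g$.} Let $\xi\in\g$, $w\in I$ and $\e<\e'<\e_1$. For small real $t$, pull-back by $\exp t\xi$ is a bounded operator $E_\R(T_{\e'})\to E_\R(T_\e)$. It sends $\n_{\e'}$ into $\n_\e$, because $\NN$ is normal. Thus $(\exp t\xi)^*w\in\overline{\n_\e}$. Differentiating at $t=0$ gives $[\xi,w]\in\overline{\n_\e}$.

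\emph{$I=\g$.} We use a computation of the kind found in \cite{Gra}. Let $w\in I$ and $b,c\in A$. Then $w(c)w=[w,cw]\in I$. Applying this also to the function $b\,w(c)$, we get
$$2b\,w^2(c)\,w=w\big(b\,w(c)\big)\,w-[w(c)w,\,bw]\in I .$$
Since $w^2(c^2)=2w(c)^2+2c\,w^2(c)$, the field $v=w(c)^2w$ satisfies $Av\subset I$. For every $\xi\in\g$ it follows that
$$w(c)^3\xi=v(c)\xi=[v,c\xi]-[cv,\xi]-\xi(c)v\in I .$$
Hence $S\g\subset I$. As $S$ is a unit of $A$, we have $I=\g$.

Now let $2\e<\e_1$. The compact set $\overline{T_\e}$ is a sublevel set of a plurisubharmonic exhaustion of $T_{\e_1}$. By the Oka--Weil theorem \cite[Chapter V]{Ho}, functions holomorphic near $\overline{T_\e}$ are uniform limits on it of functions holomorphic on $T_{\e_1}$. Apply this to the components of $u\in E_\R(T_{2\e})$, project by $D\pi$, and average over $\iota$ and conjugation. We find that $u|_{T_\e}$ is a limit of restrictions of elements of $\g=I$.
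\end{proof}

\subsection{Proof of Main Theorem 1 for $n\geq2$}

\begin{thm}\label{whole}
A normal subgroup $\NN$ of $G(W,\iota)$ without fixed point is equal to $G(W,\iota)$.
\end{thm}

\begin{proof}
Let $\e$ be small. For $u$ near $0$ in $E_\R(T_\e)$, define $\Theta(u)\in E_\R(T_\e)$ by
$$\langle\Theta(u)\rangle=\langle R(u)\rangle^{-1}\circ\langle u\rangle .$$
This diffeomorphism belongs to $\NN$. By \eqref{compose}, $\Theta$ is real analytic and $D\Theta(0)=\id-K$, where $Ku$ is the restriction of $DR(0)u\in E_\R(T_{2\e})$. By Montel's theorem $K$ is compact. So the range $\mathcal R$ of $\id-K$ is closed and has finite codimension.

We have $u=(u-Ku)+Ku$, and $Ku\in\overline{\n_\e}$ by Proposition \ref{dense}. Hence $\mathcal R+\n_\e$ is dense. It is also closed, since it contains $\mathcal R$. So there are curves $\gamma_1,\dots,\gamma_k$ in $\NN$ whose velocities, together with $\mathcal R$, span $E_\R(T_\e)$. Define $w(t,u)\in E_\R(T_\e)$ by
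$$\langle w(t,u)\rangle=\langle\gamma_1(t_1)\rangle\circ\cdots\circ\langle\gamma_k(t_k)\rangle\circ\langle\Theta(u)\rangle\in\NN .$$
This map is real analytic near the origin of $\R^k\times E_\R(T_\e)$. Its derivative at the origin is onto and has finite-dimensional kernel. By the implicit function theorem, its image is a neighbourhood of $0$. Thus, \emph{for every small enough $\e$, we have $\langle w\rangle\in\NN$ for all $w$ near $0$ in $E_\R(T_\e)$.}

Let $f\in G(W,\iota)$, and take an equivariant isotopy from $\id$ to $f$. Subdivide it finely, approximate the intermediate maps by equivariant analytic ones, and join consecutive maps by \eqref{seg}. We obtain finitely many equivariant isotopies $f_\lambda$, each analytic in $(\lambda,x)$, which lead from $\id$ to $f$. For $\e$ small, the maps $f_\mu\circ f_\lambda^{-1}$ are holomorphic on $T_\e$ and tend there uniformly to the identity as $|\mu-\lambda|\to0$. They belong to $\NN$ when $|\mu-\lambda|$ is small. Hence $f\in\NN$.
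\end{proof}

\begin{proof}[Proof of Main Theorem 1 for $n\geq2$]
Let $\mathcal H$ be a non-trivial normal subgroup of $G(M)$, and put $\NN=\mathcal H\cap G(W,\iota)$. By Proposition \ref{gen} and Theorem \ref{comp}(2), $\NN$ contains an element which is not the identity on any component of $N$. This element also moves points of $M$ and of $\iota(M)$.

The flows of invariant analytic fields act transitively on $M$, on $\iota(M)$ and on each component of $N$. Being normal in $G(W,\iota)$, the group $\NN$ therefore has no fixed point. By Theorem \ref{whole}, $G(W,\iota)\subset\mathcal H$.

By Theorem \ref{comp}(2) again, $\mathcal H$ contains every analytic dilatation. These generate $G(M)$ by Proposition \ref{gen}.
\end{proof}

\section{Localization of complex singularities}\label{s4}

For a small positive smooth invariant function $\psi$ on $W$, put
$$\Omega(\psi)=\{z\in T_{\e_0}:\ |\im z|<\psi(x(z))\}.$$

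\subsection{A splitting lemma}

The next lemma is a variant of F.~Forstneri\v c's splitting lemma for biholomorphic maps \cite[Theorem 4.1]{Fo}, and is proved by the same iteration. We need to keep track of the symmetries and of the dependence on $u$.

\begin{lem}\label{split}
Let $\psi>0$ and $\alpha,\beta\geq0$ be smooth invariant functions on $W$, where $\alpha$ and $\beta$ have disjoint supports. Let $0<\rho'<\rho\leq1$. For every small enough $\e$ there is a holomorphic map
$$u\longmapsto(a,b)\in E\big(\Omega(\rho'\e(\psi+\alpha))\big)\times E\big(\Omega(\rho'\e(\psi+\beta))\big),$$
defined near $0$ in $E(\Omega(\rho\e\psi))$ and vanishing at $0$, with the following property. If $u$ is real, then $a$ and $b$ are real, and $\langle u\rangle=\langle a\rangle\circ\langle b\rangle$ on $W$.
\end{lem}

\begin{proof}
For $0<t\leq1$ put $A_t=\Omega(t\e(\psi+\alpha))$ and $B_t=\Omega(t\e(\psi+\beta))$. Then
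$$A_t\cap B_t=\Omega(t\e\psi),\qquad A_t\cup B_t=\Omega(t\e(\psi+\alpha+\beta)).$$
For $\e$ small, the function $|\im z|^2-t^2\e^2(\psi+\alpha+\beta)^2(x(z))$ is strictly plurisubharmonic on $T_{\e_0}$. So $A_t\cup B_t$ is pseudoconvex and relatively compact in $T_{\e_0}$. Fix such an $\e$. The constants below may depend on it. For $t'<t$, the distance from $A_{t'}$ to $X\setminus A_t$ is at least a constant times $t-t'$, and the same holds for $B$ and $A\cap B$.

\emph{The linear problem.} Let $\chi$ be a smooth invariant function on $W$, equal to $0$ near the support of $\alpha$ and to $1$ near that of $\beta$. Extend it to the tube as $\chi(x(z))$. Let $u\in E(A_t\cap B_t)$. Then $\chi u$ extends by zero to $A_t$, and $(1-\chi)u$ extends by zero to $B_t$. The form $u\,\bar\partial\chi$ extends by zero to a bounded $\bar\partial$-closed form on $A_t\cup B_t$, with values in $\C^\ell$.

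We use H\"ormander's $L^2$ estimate in the following form \cite{Ho,De}. On a pseudoconvex open subset of $T_{\e_0}$, every square integrable $\bar\partial$-closed $(0,1)$-form has a primitive whose $L^2$ norm is at most a constant times its own, and the constant does not depend on the subset. Let $y$ be the primitive of $u\,\bar\partial\chi$ of minimal norm, and put
$$P_tu=D\pi\cdot(\chi u-y),\qquad Q_tu=D\pi\cdot((1-\chi)u+y).$$
These are holomorphic vector fields on $A_t$ and $B_t$ respectively. They are linear in $u$, and their sum is $u$. After averaging the operators over $\iota$ and conjugation, the fields are invariant, and real when $u$ is real. The mean value inequality gives
\begin{equation}\label{lin}
\|P_tu\|_{A_{t'}}+\|Q_tu\|_{B_{t'}}\leq C(t-t')^{-n}\|u\| .
\end{equation}

\emph{The iteration.} Put $t_\infty=(\rho+\rho')/2$ and $t_j=t_\infty+2^{-j}(\rho-t_\infty)$. Starting from $u_0=u$, set $p_j=-P_{t_j}u_j$ and $q_j=-Q_{t_j}u_j$. Define $u_{j+1}\in E(A_{t_{j+1}}\cap B_{t_{j+1}})$ by
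$$\langle u_{j+1}\rangle=\langle p_j\rangle\circ\langle u_j\rangle\circ\langle q_j\rangle .$$
Apply \eqref{lin} with $t'=(t_j+t_{j+1})/2$, and then \eqref{compose}. The step is defined as long as $2^{(n+1)j}\|u_j\|$ is small. Since $p_j+u_j+q_j=0$, it satisfies
$$\|u_{j+1}\|\leq C'\,2^{(2n+1)j}\|u_j\|^2 .$$
The numbers $v_j=C'\,2^{(2n+1)(j+1)}\|u_j\|$ thus obey $v_{j+1}\leq v_j^2$. For $u$ in a small ball, all the steps are defined and $v_j\leq v_0^{2^j}$.

Fix $t_*$ with $\rho'<t_*<t_\infty$. By this estimate and Cauchy's inequalities, the compositions
$$\langle p_j\rangle\circ\cdots\circ\langle p_0\rangle\ \text{ on }A_{t_*},\qquad
\langle q_0\rangle\circ\cdots\circ\langle q_j\rangle\ \text{ on }B_{t_*}$$
converge, uniformly in $z$ and $u$, to maps $F_A$ and $F_B$ within $O(\|u\|)$ of the identity. Define $\langle a\rangle=F_A^{-1}$ on $A_{\rho'}$ and $\langle b\rangle=F_B^{-1}$ on $B_{\rho'}$. Each step is holomorphic in $u$ and preserves reality, so the same holds for $a$ and $b$. For real $u$ we have $F_A\circ\langle u\rangle\circ F_B=\id$ on $W$, which is the required identity.
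\end{proof}

\subsection{Proof of the Preparation Theorem}

\emph{Expanding elements of $\NN$.} Let $p\in W$. As before, choose $\nu\in\NN$ with $q=\nu^{-1}(p)\notin\{p,\iota(p)\}$. Take an invariant analytic field which has zero $1$-jet at $q$ and vanishes at $p$ with linear part $(\log10)\,\id$. Let $a$ be its time-one map. Then $[a,\nu]\in\NN$ fixes $p$, with derivative $10\,\id$.

By compactness there are elements $\nu_1,\dots,\nu_m\in\NN$ and a cover of $W$ by invariant open sets $U_1,\dots,U_m$ such that $|D\nu_i\cdot v|\geq9|v|$ for all vectors $v$ tangent to $U_i$. By \eqref{first}, there is $\Lambda\geq1$ such that, on a fixed neighbourhood of $W$ in $X$,
\begin{equation}\label{expand}
|\im\nu_i^{-1}(z)|\leq\Lambda|\im z|,\qquad\quad
|\im\nu_i(z)|\geq8\,|\im z|\ \text{ if }x(z)\in U_i .
\end{equation}

\emph{Factorization.} Let $(\theta_i)$ be an invariant smooth partition of unity subordinate to $(U_i)$. Put
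$$\psi_0=1,\qquad\psi_i=1+8\Lambda(\theta_1+\dots+\theta_i).$$
Let $\alpha_i\geq0$ be smooth and invariant, equal to $8\Lambda$ outside $U_i$ and to $0$ near the support of $\theta_i$. Choose $1=\rho_0>\rho_1>\dots>\rho_m=\frac12$, and let $\e$ be small.

Start from $b_0=u\in E(T_\e)$. For $i=1,\dots,m$, apply Lemma \ref{split} to $b_{i-1}$, with the functions $\psi_{i-1}$, $\alpha_i$, $8\Lambda\theta_i$ and the numbers $\rho_i<\rho_{i-1}$. This gives fields $a_i$ and $b_i$, holomorphic in $u$. For real $u$ they satisfy
\begin{equation}\label{fact}
\langle u\rangle=\langle a_1\rangle\circ\cdots\circ\langle a_m\rangle\circ\langle b_m\rangle\qquad\text{in }G(W,\iota).
\end{equation}
The field $b_m$ is defined on $T_{4\e}$. The field $a_i$ is defined on $\Omega_i=\Omega(\e(1+\alpha_i)/2)$. This set contains $T_{\e/2}$, and also every $z\in T_{4\Lambda\e}$ with $x(z)\notin U_i$.

\emph{Conjugation.} Let $z\in\overline{T_{3\e}}$ and $z'=\nu_i^{-1}(z)$. By \eqref{expand} we have $|\im z'|\leq3\Lambda\e$, and $|\im z'|\leq3\e/8$ if $x(z')\in U_i$. So $\nu_i^{-1}(\overline{T_{3\e}})$ is a compact subset of $\Omega_i$. For small $u$, the map $\nu_i\circ\langle a_i\rangle\circ\nu_i^{-1}$ is therefore holomorphic on $T_{3\e}$. It depends holomorphically on $u$ and is the identity for $u=0$. By \eqref{compose}, the formula
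$$\langle R(u)\rangle=\big(\nu_1\langle a_1\rangle\nu_1^{-1}\big)\circ\cdots\circ\big(\nu_m\langle a_m\rangle\nu_m^{-1}\big)\circ\langle b_m\rangle$$
defines a holomorphic map $R$ with values in $E(T_{2\e})$. It vanishes at $0$ and sends real fields to real fields. Since the $\nu_i$ belong to $\NN$, comparison with \eqref{fact} gives $\langle R(u)\rangle\equiv\langle u\rangle$ modulo $\NN$. \qed

\section{Uniform simplicity for products}\label{s5}

Let $M=M'\times\R$ be as in Main Theorem 2. It is non-compact and of finite type, so Section \ref{s2} applies to it. Let $y$ be the coordinate on $\R$, and put $t(x,y)=(x,y+1)$. A \emph{translation} is a conjugate of $t$ in $D(M)$.

\subsection{Stability of translations}

Smooth translations are studied in \cite{Li}. Assertion (2) below is close in spirit to the solution of Abel's equation in \cite{BL}.

\begin{lem}\label{transl}\
\begin{enumerate}
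\item The translations form an open subset of $D(M)$.
\item An analytic translation is conjugate to $t$ in $G(M)$.
\item Every $k\in D_c(M)$ is the product of a translation and the inverse of a translation.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Let $f$ be close to $t$, so that in particular $y\circ f\geq y+\frac12$. Replace the parameter in \eqref{seg} by a cut-off function of $y$. This gives a diffeomorphism $h_0$ equal to $\id$ on $\{y\leq\frac13\}$ and to $ft^{-1}$ on $\{y\geq\frac23\}$. Put
$$h=f^jh_0t^{-j}\quad\text{on }\{j\leq y\leq j+1\},\qquad j\in\Z .$$
These formulas agree near the hypersurfaces $\{y=j\}$. So $h$ is a local diffeomorphism, and $ht=fh$.

Let $P=\{y\geq0\}$. Then $h$ maps $\{j\leq y<j+1\}$ bijectively onto $f^j(P)\setminus f^{j+1}(P)$, and these sets partition $M$. Hence $h$ is a diffeomorphism. The same construction along the isotopy \eqref{seg} from $t$ to $f$ joins $\id$ to $h$. So $f$ is a translation.

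(2) Let $f=hth^{-1}$ be analytic, with $h\in D(M)$. Then $M/t$ and $M/f$ are analytic manifolds, and $h$ induces a smooth diffeomorphism between them. By \S\ref{approx} it is isotopic to an analytic diffeomorphism. Lift this isotopy, starting from $h$. Its endpoint is an element of $G(M)$ which conjugates $t$ to $f$.

(3) After an affine change of $y$, we may assume that $k$ and its isotopy are supported in $\{0<y<1\}$. Then $h=\prod_{j\geq0}t^jkt^{-j}$ belongs to $D(M)$, and $k=(hth^{-1})\,t^{-1}$.
\end{proof}

\subsection{Proof of Main Theorem 2}

By Lemma \ref{four} and Theorem \ref{comp}(1), every element of $D(M)$ is a product of four factors, each conjugate to some $(\sigma k)^{\pm1}$ with $k\in D_c(M)$. We use this twice.

First let $f\in G(M)$. By Lemma \ref{normal} applied with $g=t$, the map $\sigma$ is a product of at most $C(\id)$ translations or inverses of translations. By Lemma \ref{transl}(3), each $k$ requires two more. So $f$ is a product of at most $C_1=4(C(\id)+2)$ translations or inverses of translations. By Lemmas \ref{transl}(1) and \ref{transfer}(2), they can be taken analytic. By Lemma \ref{transl}(2), $f$ is then a product of at most $C_1$ conjugates of $t^{\pm1}$ in $G(M)$.

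Next, fix a decomposition of $t$ itself into four factors, with elements $k_1,\dots,k_4\in D_c(M)$, and put $C_2=\sum_iC(k_i)$. Let $g\in G(M)$ be different from the identity. By Lemma \ref{normal}, $t$ is a product of at most $C_2$ conjugates of $g^{\pm1}$ in $D(M)$. By Lemmas \ref{transl}(1) and \ref{transfer}(1), some analytic translation is such a product in $G(M)$. By Lemma \ref{transl}(2), so is $t$.

The theorem follows with $C=C_1C_2$. For $M=\R$ it gives the remaining case of Main Theorem 1. \qed

\begin{thebibliography}{99}

\bibitem{Ba} {\sc A. Banyaga}, {\it The structure of classical diffeomorphism groups}, Kluwer, (1997).

\bibitem{BL} {\sc G. Belitskii, Yu. Lyubich}, {\it The real-analytic solutions of the Abel functional equation}, Studia Math., {\bf 134}, (1999).

\bibitem{BIP} {\sc D. Burago, S. Ivanov, L. Polterovich}, {\it Conjugation-invariant norms on groups of geometric origin}, Adv. Stud. Pure Math., {\bf 52}, (2008).

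\bibitem{De} {\sc J.-P. Demailly}, {\it Estimations $L^2$ pour l'op\'erateur $\bar\partial$ d'un fibr\'e vectoriel holomorphe semi-positif au-dessus d'une vari\'et\'e k\"ahl\'erienne compl\`ete}, Ann. Sci. \'Ecole Norm. Sup., {\bf 15}, (1982).

\bibitem{Ep} {\sc D. B. A. Epstein}, {\it The simplicity of certain groups of homeomorphisms}, Compositio Math., {\bf 22}, (1970).

\bibitem{Fo} {\sc F. Forstneri\v c}, {\it Noncritical holomorphic functions on Stein manifolds}, Acta Math., {\bf 191}, (2003).

\bibitem{Gra} {\sc J. Grabowski}, {\it Isomorphisms and ideals of the Lie algebras of vector fields}, Invent. Math., {\bf 50}, (1978).

\bibitem{Gr} {\sc H. Grauert}, {\it On Levi's problem and the imbedding of real-analytic manifolds}, Ann. of Math., {\bf 68}, (1958).

\bibitem{He} {\sc M. Herman}, {\it Sur le groupe des diff\'eomorphismes $\R$-analytiques du tore}, Lecture Notes in Math., {\bf 484}, (1975).

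\bibitem{Hi} {\sc M. Hirsch}, {\it Differential topology}, Springer, (1976).

\bibitem{Ho} {\sc L. H\"ormander}, {\it An introduction to complex analysis in several variables}, North-Holland, (1990).

\bibitem{Li} {\sc W. Ling}, {\it Translations on $M\times\R$}, Proc. Sympos. Pure Math., {\bf 32}, part 2, (1978).

\bibitem{McD} {\sc D. McDuff}, {\it The lattice of normal subgroups of the group of diffeomorphisms or homeomorphisms of an open manifold}, J. London Math. Soc., {\bf 18}, (1978).

\bibitem{Mo} {\sc C. B. Morrey}, {\it The analytic embedding of abstract real-analytic manifolds}, Ann. of Math., {\bf 68}, (1958).

\bibitem{Ry} {\sc T. Rybicki}, {\it Boundedness of certain automorphism groups of an open manifold}, Geom. Dedicata, {\bf 151}, (2011).

\bibitem{Sch} {\sc P. A. Schweitzer}, {\it Normal subgroups of diffeomorphism and homeomorphism groups of $\R^n$ and other open manifolds}, Ergodic Theory Dynam. Systems, {\bf 31}, (2011).

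\bibitem{Th} {\sc W. Thurston}, {\it Foliations and groups of diffeomorphisms}, Bull. Amer. Math. Soc., {\bf 80}, (1974).

\bibitem{Ts} {\sc T. Tsuboi}, {\it On the group of real analytic diffeomorphisms}, Ann. Sci. \'Ecole Norm. Sup., {\bf 42}, (2009).

\end{thebibliography}

\end{document}
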